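\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\medskip\noindent\textbf{Remark}.}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\title[3D Elliptic Systems in Graph Domains]{Boundedness and Wiener Type
Regularity for 3D Elliptic Systems in Graph Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We study the Dirichlet problem for an arbitrary symmetric strongly elliptic
system with constant coefficients in $\dR^3$. This class contains the Lam\'e
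system for all elastic constants and all systems of homogeneous anisotropic
elasticity. If the domain lies locally above a graph, of which not even
continuity is required, we prove that solutions are bounded, and that the
classical Wiener test decides the regularity of all boundary points with at most
countably many exceptions. The tip of an inward cusp is never an exception. No
weighted positivity is assumed. The graph condition cannot be dropped: we
construct a system and a polyhedral domain in which a solution with smooth data
is unbounded, with a singularity arbitrarily close to the strongest one that
finite energy permits.

\section{The Main Results}

Luo and Maz'ya \cite{LM} showed that Wiener's condition implies the regularity
of a boundary point for the 3D Lam\'e operator
$-\Delta-\alpha\operatorname{grad}\operatorname{div}$ when
$\alpha_-<\alpha<\alpha_+$, where $\alpha_-\approx-0.194$ and
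$\alpha_+\approx1.524$. The upper bound corresponds to a Poisson ratio of about
$0.17$. Their proof, modelled on \cite{M02}, rests on the positivity of the
operator with its fundamental matrix as a weight. They also showed that this
positivity fails when $\alpha$ is large or close to $-1$.

Results without restrictions on the coefficients have required special geometry.
In 3D Lipschitz domains, continuity up to the boundary is due to Dahlberg and
Kenig \cite{DK} for the Lam\'e system; see Shen \cite{Sh} for general symmetric
systems. The estimates there depend on the Lipschitz constant. The vertex of an
arbitrary cone was treated by Maz'ya and Plamenevskii for the Lam\'e system,
while the theorem of Kozlov and Maz'ya for general symmetric systems requires
the cone to lie above a graph; both are presented in \cite{KMR}. None of this
covers, for example, the Lebesgue spine.

Here we consider all symmetric systems, and all domains that lie locally above a
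graph. Let
\[
  Lu=-A^{ij}D_{ij}u,\qquad u=(u_1,\dots,u_N)^T,\qquad x\in\dR^3,
\]
with summation over $i,j$, where $A^{ij}=A^{ji}$ are constant real symmetric
$N\times N$ matrices and
\[
  \Lambda^{-1}|\xi|^2I\le L(\xi):=A^{ij}\xi_i\xi_j\le\Lambda|\xi|^2I .
\]
Every real, formally self-adjoint, strongly elliptic homogeneous system of
second order with constant coefficients can be written in this way. For a
bounded open set $\Omega$ we consider the problem
\begin{equation}\label{dir}
  Lu=f\ \text{ in }\Omega,\qquad u\in\mathring H^1(\Omega).
\end{equation}

\begin{definition}
An open set $\Omega$ is monotone in a ball $B$ if there is a unit vector $e$
such that $x+te\in\Omega$ whenever $x\in\Omega\cap B$, $t>0$ and $x+te\in B$.
It is a graph domain if every boundary point is the center of a ball in which
$\Omega$ is monotone.
\end{definition}

The model is $\{x_3>g(x_1,x_2)\}$ with an arbitrary upper semicontinuous
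$g:\dR^2\to[-\infty,\infty]$. All domains with continuous boundary are graph
domains, and cracks and infinite families of spines parallel to $e$ are allowed
as well.

Elements of $\mathring H^1(\Omega)$ are extended by zero. By a \emph{local
solution} in a ball $B$ we mean a function $u\in H^1(B)$ that vanishes
quasi-everywhere (q.e.) on $B\setminus\Omega$ and satisfies $Lu=0$ in
$\Omega\cap B$. We write $B_r=B_r(O)$, where $O$ is the origin.

\begin{theorem}\label{thm_bd}
Let $\Omega$ be monotone in $B_R$ and let $u$ be a local solution in $B_R$. Then
\[
  \sup_{\Omega\cap B_{R/2}}|u|^2+\sup_{0<r\le R/2}\frac1r\int_{B_r}|Du|^2\,dx
  \le\frac{C}{R^3}\int_{B_R}|u|^2\,dx,
\]
where $C$ depends only on $N$ and $\Lambda$.
\end{theorem}

\begin{corollary}\label{cor_green}
In a bounded graph domain, the solution of \eqref{dir} and Green's matrix
satisfy
\[
  \sup_\Omega|u|\le C\|f\|_{L^2(\Omega)},\qquad |G(x,y)|\le C|x-y|^{-1},
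\]
with $C$ depending on $N$, $\Lambda$ and $\Omega$.
\end{corollary}

Both statements are established in Section \ref{sec_bd}. We use the notion of
regularity from \cite{LM}.

\begin{definition}
A point $y\in\partial\Omega$ is regular for $L$ if the solution of \eqref{dir}
tends to zero at $y$ for every $f\in C_0^\infty(\Omega)$.
\end{definition}

Let $\capa$ denote the harmonic capacity. Wiener's condition at $y$ is
\begin{equation}\label{wiener}
  \int_0^1\capa\bigl(\bar B_r(y)\setminus\Omega\bigr)\,r^{-2}\,dr=\infty .
\end{equation}

\begin{theorem}\label{thm_w}
Let $\Omega$ be a bounded graph domain.
\begin{itemize}
\item[(a)] If $y\in\partial\Omega$ is regular for $L$, then \eqref{wiener}
holds.
\item[(b)] If \eqref{wiener} holds and
$\liminf_{r\to0}r^{-1}\capa(\bar B_r(y)\setminus\Omega)=0$, then $y$ is regular
for $L$.
\item[(c)] At most countably many boundary points satisfy \eqref{wiener} without
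being regular for $L$.
\end{itemize}
\end{theorem}

Section \ref{sec_w} contains the proof. By (a) and (b), Wiener's test is
necessary and sufficient at the tip of any inward cusp of a graph domain,
whatever the elastic material. By (c) and Kellogg's theorem for the Laplacian,
the irregular points for $L$ form a set of capacity zero.

The last result shows that the graph condition matters even for piecewise flat
boundaries.

\begin{theorem}\label{thm_ex}
Let $0<\beta<1/2$. There exist
\begin{itemize}
\item real symmetric positive definite $3\times3$ matrices $A_1,A_2,A_3$,
\item a domain $\Omega$, obtained from the cube $(-1,1)^3$ by removing finitely
many closed four-sided pyramids that meet only at their common apex $O$,
\item a function $f\in C_0^\infty(\Omega)$,
\end{itemize}
such that the solution of \eqref{dir} for $L=-\sum_kA_kD_{kk}$ satisfies
\[
  r^{-3}\int_{B_r}|u|^2\,dx\ge c\,r^{-2\beta}\qquad
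  \text{for some $c>0$ and all small } r .
\]
In particular $u$ is unbounded at $O$, although \eqref{wiener} holds there.
\end{theorem}

The construction occupies Section \ref{sec_ex}. The bound $1/2$ is optimal
because $H^1\subset L^6$. Thus the graph hypothesis in the theorem of Kozlov and
Maz'ya cannot be removed. Unbounded solutions at a conical point were found by
Maz'ya, Nazarov and Plamenevskii \cite{MNP} for non-self-adjoint second order
operators in dimensions $n\ge5$, and by Maz'ya and Nazarov \cite{MN} for fourth
order operators with $n\ge8$. We know of no earlier conical example in dimension
three.

\begin{remark}
Two questions are not settled here. We do not know whether the countable set in
Theorem \ref{thm_w}(c) is always empty. Nor do we know whether the system in
Theorem \ref{thm_ex} can be taken from linear elasticity.
\end{remark}

Some of the tools are borrowed. Lemma \ref{lem_shift} is a one-directional form
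of Savar\'e's translation argument \cite{Sa}, itself a discrete Rellich
identity. Lemma \ref{lem_hom} follows the test function method of Cioranescu and
Murat \cite{CM}; for systems see also \cite{DT}. The use of thin cones as
obstacles goes back to \cite{MNP,MN}.

\section{Proof of Theorem \ref{thm_bd}}\label{sec_bd}

We separate the scales at which the complement of $\Omega$ has large capacity
from those at which it has small capacity. The former are handled by translating
$u$ in the direction $e$. At the latter, the complement acts on $u$ through a
scalar measure times one fixed matrix, and this matrix supplies a Lyapunov
function.

After a rotation, $e=e_3$. We write $x=(x',x_3)$. The origin need not lie on
$\partial\Omega$. Constants $c,C$ depend only on $N$ and $\Lambda$, and
$\|\cdot\|$ is the norm of $L^2(\dR^3)$. Let $\dot H^1$ be the space of
$v\in L^6(\dR^3)$ with $Dv\in L^2$, and put
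$\sB(u,v)=\int A^{ij}D_ju\cdot D_iv\,dx$. Plancherel's theorem and the product
rule give, for a compactly supported scalar cutoff $\eta$,
\begin{equation}\label{cacc}
  \Lambda^{-1}\|D(\eta v)\|^2\le\sB(\eta v,\eta v)
  =\sB(v,\eta^2v)+\int L(D\eta)v\cdot v\,dx .
\end{equation}
The fundamental matrix of $L$ is given by the classical formula
\begin{equation}\label{fund}
  \Phi(x)=\frac1{8\pi^2|x|}\int_{|\xi|=1,\ \xi\perp x}L(\xi)^{-1}\,ds_\xi .
\end{equation}
It is even, symmetric, positive definite, homogeneous of degree $-1$ and smooth
off the origin.

We use the following standard facts.
\begin{itemize}
\item[(F1)] A function in $H^1(\dR^3)$ belongs to $\mathring H^1$ of an open set
if and only if it vanishes q.e.\ off that set \cite[Theorem 9.1.3]{AH}. Call
$\phi\in H^1$ \emph{admissible} if it has compact support in $B$ and vanishes
q.e.\ off $\Omega$. Then $\sB(u,\phi)=0$ for every local solution $u$ in $B$.
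\item[(F2)] A compact set $K$ has an equilibrium measure $\nu$, whose potential
$U=(4\pi|x|)^{-1}*\nu$ satisfies $0\le U\le1$, $U=1$ q.e.\ on $K$, and
$\nu(K)=\|DU\|^2=\capa K$. Moreover
$\capa(K\cup K')+\capa(K\cap K')\le\capa K+\capa K'$; see \cite{La}.
\item[(F3)] If $v$ is of class $H^1$ near $\bar B_r$ and vanishes q.e.\ on a
compact set $K\subset\bar B_r$, then
$\capa K\cdot r^{-3}\int_{B_r}|v|^2\le C\int_{B_r}|Dv|^2$
\cite[Chapter 10]{M85}.
\end{itemize}

For a local solution $u$ in $B_R$ and $r\le R$, set
\begin{gather*}
  E(r)^2=\frac1r\int_{B_r}|Du|^2\,dx,\qquad
  M(r)^2=E(r)^2+\frac1{r^3}\int_{B_r}|u|^2\,dx,\\
  \gamma(r)=r^{-1}\capa(\bar B_r\setminus\Omega)\le4\pi .
\end{gather*}
By \eqref{cacc} and (F3),
\begin{equation}\label{basic}
  M(r/2)^2\le Cr^{-3}\int_{B_r}|u|^2\,dx\quad(r\le R),\qquad
  \gamma(r)M(r)^2\le CE(r)^2\quad(r<R).
\end{equation}

We begin with translations. Let $u_h(x)=u(x-he_3)$.

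\begin{lemma}\label{lem_shift}
If $\Omega$ is monotone in $B_R$ and $u$ is a local solution in $B_R$, then
\[
  \int_{B_{R/4}}|Du-Du_h|^2\,dx\le Ch\,E(R)M(R),\qquad 0<h<R/8 .
\]
\end{lemma}

\begin{proof}
Let $R=1$ and $w=u-u_h$. Take $\eta\in C_0^\infty(B_{1/2})$ equal to $1$ on
$B_{1/4}$. By monotonicity $\eta^2u_h$ is admissible. Hence
\[
  \sB(u,\eta^2u)=\sB(u,\eta^2u_h)=\sB(u_h,\eta^2u_h)=0,
\]
the last equality being obtained by translation. It follows that
\begin{align*}
  \sB(w,\eta^2w)&=-\sB(u_h,\eta^2u)=\sB(w,\eta^2u)-\sB(u,\eta^2w)\\
  &=\int D_i(\eta^2)\bigl(A^{ij}D_jw\cdot u-A^{ij}D_ju\cdot w\bigr)\,dx .
\end{align*}
Integrating the first term by parts, we bound this by
$C\|w\|_{L^2(B_{1/2})}M(1)$. Since $\|w\|_{L^2(B_{1/2})}\le hE(1)$, the claim
follows from \eqref{cacc}.
\end{proof}

\begin{lemma}\label{lem_tube}
For every $\eps>0$ there is $\tau=\tau(\eps,N,\Lambda)\in(0,1/4)$ such that any
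local solution in $B_\rho$ satisfies, with $r=\tau\rho$,
\begin{equation}\label{tube}
  E(r)^2\le\eps M(\rho)^2+\frac{16}{r\rho}\int_0^{\rho/8}\!\!\int_{B_r}
  |Du-Du_h|^2\,dx\,dh .
\end{equation}
Consequently, under the assumptions of Lemma \ref{lem_shift},
\begin{equation}\label{morrey}
  E(r)^2\le\eps M(r/\tau)^2+C\tau^{-1}E(R)M(R),\qquad 0<r\le\tau R .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=1$. We first show that a thin tube carries little energy. Fix a small
$s>0$. Since $\int_0dt/(t|\log t|)=\infty$, there are $\tau\in(0,s)$ and a
Lipschitz function $0\le\psi(x')\le1$ such that $\psi=1$ for $|x'|\le\tau$,
$\psi=0$ for $|x'|\ge s$, and $|D\psi|\le s/(|x'|\,|\log|x'||)$. Take
$\eta\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$. The planar Hardy inequality
on horizontal slices gives
\[
  \int\frac{|\eta u|^2}{|x'|^2\log^2|x'|}\,dx\le4\|D(\eta u)\|^2 .
\]
Apply \eqref{cacc} with the cutoff $\eta\psi$ and use
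$\|u\|_{L^6(B_1)}\le CM(1)$. We get
\[
  \int_{B_{1/2}\cap\{|x'|<\tau\}}|Du|^2\,dx\le C(s^2+s^{4/3})M(1)^2
  \le\frac{\eps}{32}M(1)^2
\]
if $s$ is small enough. Now average the inequality
\[
  \int_{B_\tau}|Du|^2\,dx\le2\int_{B_\tau-he_3}|Du|^2\,dx
  +2\int_{B_\tau}|Du-Du_h|^2\,dx
\]
over $0<h<1/8$. The balls $B_\tau-he_3$ lie in the tube, and a given point
belongs to them for a set of $h$ of length at most $2\tau$. This proves
\eqref{tube}.
\end{proof}

We turn to the scales of small capacity. The matrix that governs them is
\[
  Q=\bigl(4\pi\Phi(e_3)\bigr)^{-1}.
\]
The next lemma says that, for a small set made of vertical segments, the
capacitary distribution for $L$ is almost $Q$ times the harmonic one.

\begin{lemma}\label{lem_corr}
Let $K_0$ be compact, $K=K_0-[0,\frac12]e_3$, and $\kappa=\capa K\le1$. Let
$\nu$ be the equilibrium measure of $K$ and $W=(\Phi*\nu)Q$. There is a matrix
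function $Y\in\dot H^1$ such that
\[
  W+Y=I\ \text{ q.e.\ on }K,\qquad\|DY\|\le C\kappa^{13/24}.
\]
\end{lemma}

\begin{proof}
We may assume $\kappa>0$. Let $U$ be the equilibrium potential of $K$. We claim
that
\begin{equation}\label{d3}
  \|D_3U\|^2\le C\kappa^{3/2}.
\end{equation}
Put $K_t=K_0-[0,t]e_3$. For $0<h\le t$, the sets $K_t$ and $K_t-he_3$ have union
$K_{t+h}$, and their intersection contains a translate of $K_{t-h}$. By (F2),
the nondecreasing function $t\mapsto\capa K_t$ is therefore concave. Thus
$\capa K_{1/2+h}-\kappa\le2h\kappa$ for all $h>0$. For nested compact sets, the
Dirichlet integral of the difference of the equilibrium potentials equals the
difference of the capacities. Comparing $U$ and its translate with the potential
of $K_{1/2+h}$, we find $\|DU-DU_h\|^2\le8h\kappa$.

Average this over $0<h<H$ and use Plancherel's theorem. The mean of
$|1-e^{ih\xi_3}|^2$ is at least $1$ when $|\xi_3|\ge2/H$, so these frequencies
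contribute at most $CH\kappa$ to $\|D_3U\|^2$. Since
$|\hat U|\le\kappa|\xi|^{-2}$, the other frequencies contribute at most
\[
  C\kappa^2\int_{|\xi_3|<2/H}\xi_3^2|\xi|^{-4}\,d\xi\le C\kappa^2/H .
\]
The choice $H=\kappa^{1/2}$ gives \eqref{d3}.

For $0<t\le1/2$ define
\[
  U^t=\min\{U/(1-t),1\},\qquad\psi=t^{-1}(U-1+t)_+ .
\]
The function $U^t$ is the potential of a positive measure $\nu^t$, which
vanishes on the open set $\{\psi>0\}$. We have
\[
  \int_{\{\psi>0\}}|DU|^2\,dx=t\int\psi\,d\nu=t\kappa,
\]
and so $\|D(U^t-U)\|^2\le Ct\kappa$. By Plancherel's theorem, the matrix
$W^t=(\Phi*\nu^t)Q$ satisfies $\|D(W^t-W)\|^2\le Ct\kappa$. Set
\[
  Y=W^t-W-\psi(W^t-I).
\]
Then $W+Y=I$ q.e.\ on $K$, and it remains to estimate the last term of $Y$.

Let $Z=W^t-U^tI$. The kernel $\Phi(x)Q-(4\pi|x|)^{-1}I$ vanishes on the
$x_3$-axis, and hence
\begin{equation}\label{Z}
  |Z(x)|\le C\int\frac{|x'-y'|}{|x-y|^2}\,d\nu^t(y)\le CU^t(x)\le C .
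\end{equation}
On $\{\psi>0\}$ we have $W^t-I=Z$. Apply \eqref{cacc} with $\eta=\psi$ to a
column $v$ of $W^t-I$; this is legitimate because both functions are bounded and
locally in $H^1$. Since $LW^t=Q\nu^t$ and $\psi=0$ $\nu^t$-a.e., the term
$\sB(v,\psi^2v)$ vanishes. Therefore
\[
  \|D(\psi(W^t-I))\|^2\le Ct^{-2}\int|Z|\,d\mu,\qquad d\mu=|DU|^2dx .
\]
The measure $\mu$ has mass $\kappa$ and potential $U-U^2/2$. The nonnegative
kernel $|x'|^2/(8\pi|x|^3)=D_{33}|x|/(8\pi)$ has Fourier transform
$\xi_3^2|\xi|^{-4}$. Mollifying the measures and using Fatou's lemma, we obtain
\[
  \iint\frac{|x'-y'|^2}{8\pi|x-y|^3}\,d\nu^t(y)\,d\mu(x)
  \le\int D_3U^t\,D_3(U-U^2/2)\,dx\le2\|D_3U\|^2 .
\]
Also $\iint(4\pi|x-y|)^{-1}d\nu^t\,d\mu=\int U^t\,d\mu\le\kappa$. Now \eqref{Z},
the Cauchy--Schwarz inequality and \eqref{d3} give
$\int|Z|\,d\mu\le C\kappa^{5/4}$. Altogether
\[
  \|DY\|^2\le C(t\kappa+t^{-2}\kappa^{5/4}),
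\]
and we take $t=\kappa^{1/12}/2$.
\end{proof}

The following estimate does not use monotonicity.

\begin{lemma}\label{lem_exc}
If $u$ is a local solution in $B_r$, then
\begin{equation}\label{exc}
  E(sr)\le C_0sE(r)+Cs^{-1/2}\gamma(r)^{1/2}M(r),\qquad0<s\le1/4,
\end{equation}
where $C_0=C_0(N,\Lambda)$.
\end{lemma}

\begin{proof}
Let $r=1$ and omit this argument. Let $U$ be the equilibrium potential of
$\bar B_1\setminus\Omega$. If $\phi\in H^2$ has compact support in $B_1$, then
$(1-U)\phi$ is admissible. As $H^2\subset L^\infty\cap W^{1,3}$,
\begin{equation}\label{force}
  |\sB(u,\phi)|=|\sB(u,U\phi)|\le C\gamma^{1/2}E\,\|\phi\|_{H^2}.
\end{equation}
Take $\zeta\in C_0^\infty(B_1)$ equal to $1$ on $B_{3/4}$, and put
$z=\Phi*(\zeta Lu)$. For $g\in L^2(B_1)$ we have
$\int z\cdot g=\sB(u,\zeta\,\Phi*g)$. So \eqref{force} gives
$\|z\|_{L^2(B_1)}\le C\gamma^{1/2}E$. The function $w=u-z$ solves $Lw=0$ in
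$B_{3/4}$, and interior estimates give $|Dw|\le CE$ and $|w|\le CM$ in
$B_{1/2}$.

Let $v=z+Uw=u-(1-U)w$, and take $\eta\in C_0^\infty(B_{1/2})$ equal to $1$ on
$B_{1/4}$. Then $\eta^2v$ is admissible, so $\sB(v,\eta^2v)=\sB(Uw,\eta^2v)$. By
\eqref{cacc},
\[
  \|D(\eta v)\|\le C\bigl(\|v\|_{L^2(B_{1/2})}+\|D(Uw)\|_{L^2(B_{1/2})}\bigr)
  \le C\gamma^{1/2}M .
\]
Hence $\|Dz\|_{L^2(B_{1/4})}\le C\gamma^{1/2}M$, and \eqref{exc} follows from
$u=w+z$.
\end{proof}

Fix $q\in(0,1/64]$ with $C_0q\le1/2$. Choose a radial nonincreasing
$\chi\in C_0^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$, let
$\chi_r(x)=\chi(x/r)$, and define a mean value of $u$ by
\[
  a(r)=\int k_r^Tu\,dx,\qquad k_r=L\bigl((1-\chi_r)\Phi\bigr).
\]
The matrix $k_r$ is smooth and supported in $B_r$, with $|k_r|\le Cr^{-3}$ and
$\int k_r=I$. By Poincar\'e's inequality,
\begin{equation}\label{poinc}
  r^{-3}\int_{B_r}|u-a(r)|^2\,dx\le CE(r)^2,\qquad
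  cM(r)\le|a(r)|+E(r)\le CM(r).
\end{equation}
For $b\in\dR^N$,
\begin{equation}\label{incr}
  b\cdot\bigl(a(qr)-a(r)\bigr)=\sB\bigl(u,(\chi_r-\chi_{qr})\Phi b\bigr).
\end{equation}
Together with \eqref{force}, this shows that
\begin{equation}\label{drift}
  |a(qr)-a(r)|\le C\gamma(r)^{1/2}E(r).
\end{equation}

\begin{lemma}\label{lem_lyap}
Let $\Omega$ be monotone in $B_r$, let $u$ be a local solution in $B_r$, and let
$\gamma(r)$ be smaller than a suitable absolute constant. Then
\[
  Qa(qr)\cdot a(qr)\le Qa(r)\cdot a(r)-c\gamma(qr)|a(r)|^2
  +C\gamma(r)^{13/24}E(r)M(r).
\]
\end{lemma}

\begin{proof}
Again let $r=1$. Apply Lemma \ref{lem_corr} to
$K_0=\bar B_{1/4}\setminus\Omega$. By monotonicity
$K\subset B_1\setminus\Omega$, so $\kappa\le\gamma$ and $u=0$ $\nu$-a.e. Put
$\phi=(\chi_1-\chi_q)\Phi Qa$. The function $(I-W-Y)\phi$ is admissible, whence
\[
  \sB(u,\phi)=\sB(u-a,W\phi)+\sB(u,Y\phi),\qquad
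  |\sB(u,Y\phi)|\le C\gamma^{13/24}E|a| .
\]
Next,
\[
  L(W\phi)=Q\phi\,\nu-2A^{ij}(D_jW)D_i\phi-A^{ij}WD_{ij}\phi .
\]
Pair this with $u-a$, and move the derivative off $W$ in the middle term. Since
$\|W\|_{L^2(B_1)}\le C\nu(K)\le C\gamma$, we get from \eqref{poinc}
\begin{align*}
  \sB(u-a,W\phi)&\le-\int(\chi_1-\chi_q)\,\Phi Qa\cdot Qa\,d\nu+C\gamma E|a|\\
  &\le-c|a|^2\nu(B')+C\gamma E|a| .
\end{align*}
Here $B'$ is the ball of radius $1/32$ centered at $-e_3/16$, on which
$\chi_1-\chi_q=1$.

The set $F=(\bar B_q\setminus\Omega)-e_3/16$ lies in $K$, at distance at least
$1/64$ from the complement of $B'$. So the potential of $\nu|_{B'}$ is at least
$1-C\gamma\ge1/2$ q.e.\ on $F$. Integrating it against the equilibrium measure
of $F$ gives $2\nu(B')\ge\capa F=q\gamma(q)$.

Finally, by \eqref{incr} with $b=Qa$ and by \eqref{drift},
\[
  Qa(q)\cdot a(q)-Qa\cdot a\le2\sB(u,\phi)+C\gamma E^2 .
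\]
Combining these estimates proves the lemma.
\end{proof}

Given $r_0$, let $r_j=q^jr_0$, and write $E_j,M_j,\gamma_j,a_j$ for the values
at $r_j$. Since $E_{j+1}\le E_j/2+C\gamma_j^{1/2}M_j$ by \eqref{exc}, we always
have
\begin{equation}\label{sumE}
  \sum_{j\le n}E_j^2\le C(E_0^2+S_n),\qquad S_n:=\sum_{j<n}\gamma_jM_j^2 .
\end{equation}

\begin{lemma}\label{lem_run}
There is $\eps_0=\eps_0(N,\Lambda)>0$ with the following property. If $\Omega$
is monotone in $B_{r_0}$, $u$ is a local solution in $B_{r_0}$, and
$\gamma_j\le\eps_0$ for $0\le j<n$, then
\[
  M_n^2+S_n\le CM_0^2 .
\]
\end{lemma}

\begin{proof}
For $j<n$ we have $\gamma_{j+1}\le\eps_0/q$ and
$M_{j+1}\le CM_j\le C(|a_j|+E_j)$. Therefore
\[
  \gamma_{j+1}M_{j+1}^2\le C\gamma_{j+1}|a_j|^2+C\eps_0E_j^2 .
\]
Moreover $\gamma_j^{13/24}E_jM_j\le\eps_0^{1/24}(\gamma_jM_j^2+E_j^2)$. Sum the
inequality of Lemma \ref{lem_lyap} over $j<n$ and use \eqref{sumE}. The result
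is
\[
  |a_n|^2+S_n\le CM_0^2+C\eps_0^{1/24}S_n .
\]
For small $\eps_0$ the last term is absorbed. Then \eqref{sumE} bounds $E_n$,
and \eqref{poinc} bounds $M_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bd}]
Let $r_0=R/2$. Fix $n$, and let $M_l$ be the largest of $M_0,\dots,M_n$. We show
that $M_l\le CM_0$. If $\gamma_j\le\eps_0$ for all $j<l$, this is Lemma
\ref{lem_run}. Otherwise let $i$ be the largest index below $l$ with
$\gamma_i>\eps_0$. Lemma \ref{lem_run}, started at $r_{i+1}$, and \eqref{basic}
give
\[
  M_l^2\le CM_{i+1}^2\le CM_i^2\le C_1E_i^2 .
\]
Also $M(\rho)^2\le C_2M_l^2$ for $r_n\le\rho\le r_0$. Here $C_1,C_2$ depend only
on $N,\Lambda$. Take $\eps=(2C_1C_2)^{-1}$ in Lemma \ref{lem_tube}. If
$r_i>\tau r_0$, then $E_i^2\le\tau^{-1}M_0^2$ and we are done. If
$r_i\le\tau r_0$, then \eqref{morrey}, applied in $B_{r_0}$, yields
\[
  M_l^2\le\tfrac12M_l^2+C\tau^{-1}M_0^2 .
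\]
As $n$ was arbitrary, we conclude with \eqref{basic} that
\begin{equation}\label{Mbound}
  M(r)^2\le CR^{-3}\int_{B_R}|u|^2\,dx,\qquad0<r\le R/2 .
\end{equation}
This contains the gradient estimate. For the pointwise estimate, apply
\eqref{Mbound} in $B_{R/2}(y)$ with $y\in\Omega\cap B_{R/2}$, and let $r\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_green}]
By compactness there is $r_*>0$ such that $\Omega$ is monotone in $B_{r_*}(x)$
for every $x\in\bar\Omega$. Let $x\in\Omega$ and $r\le r_*$. If $f=0$ in
$B_r(x)$, then Theorem \ref{thm_bd} and the energy estimate give
\begin{equation}\label{far}
  |u(x)|\le Cr^{-1/2}\|u\|_{L^6}\le Cr^{-1/2}\|f\|_{L^{6/5}} .
\end{equation}
Split a general $f\in L^2$ into its restrictions to the complement of
$B_{r_*}(x)$ and to dyadic shells about $x$. A shell of radius $r$ contributes
at most $Cr^{1/2}\|f\|_{L^2}$ to $u(x)$, and the contributions add up to $u(x)$
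by interior regularity. This proves the first bound.

Now let $r=\min\{r_*,|x-y|/3\}$. By \eqref{far} and duality,
$\|G(x,\cdot)\|_{L^6(B_r(y))}\le Cr^{-1/2}$. The rows of $G(x,\cdot)$ are local
solutions in $B_r(y)$, so Theorem \ref{thm_bd} gives $|G(x,y)|\le C/r$.
\end{proof}

\section{Proof of Theorem \ref{thm_w}}\label{sec_w}

We keep the notation of Section \ref{sec_bd} and place the boundary point at
$O$. Since capacity is monotone, \eqref{wiener} is equivalent to
$\sum_j\gamma_j=\infty$. Parts (b) and (c) will be reduced to the following
lemma.

\begin{lemma}\label{lem_cont}
Let $\Omega$ be monotone in a ball about $O$, let $u$ be a local solution there,
and let \eqref{wiener} hold at $O$. If $\liminf_{r\to0}E(r)=0$, then
$u(x)\to0$ as $\Omega\ni x\to O$.
\end{lemma}

\begin{proof}
By \eqref{Mbound}, $M(r)\le M_*<\infty$ for small $r$. So \eqref{morrey} gives,
for every $\eps>0$ and every small $R$,
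\[
  \limsup_{r\to0}E(r)^2\le\eps M_*^2+C\tau(\eps)^{-1}E(R)M_* .
\]
Let $R\to0$ along a sequence with $E(R)\to0$, and then let $\eps\to0$. We see
that $E(r)\to0$.

Suppose that $\liminf_{r\to0}M(r)>0$. Then $\gamma(r)\to0$ by \eqref{basic}.
Lemma \ref{lem_run} with small $r_0$ gives $\sum\gamma_jM_j^2<\infty$, and hence
$\sum\gamma_j<\infty$. This contradicts \eqref{wiener}. Thus
$\liminf_{r\to0}M(r)=0$, and the lemma follows from Theorem \ref{thm_bd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_w}]
For $y\in\partial\Omega$, let $X_y$ be the space of those $f\in L^2(\Omega)$ for
which the solution of \eqref{dir} tends to zero at $y$. It is closed by
Corollary \ref{cor_green}. So $y$ is regular exactly when $X_y=L^2(\Omega)$.

(a) Assume that \eqref{wiener} fails at $O$. Then $\omega:=\sum_j\gamma_j$ tends
to zero with $r_0$. Fix a unit vector $b\in\dR^N$. Let $z$ minimize $\sB(z,z)$
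among the functions in $\dot H^1$ that equal $b$ q.e.\ on
$\bar B_{r_0}\setminus\Omega$. Comparison with $b$ times the equilibrium
potential gives $\|Dz\|^2\le Cr_0\gamma_0$. Hence $u=b-z$ is a local solution in
$B_{r_0}$ with
\[
  E_0+|a_0-b|\le C\omega^{1/2}.
\]
By \eqref{Mbound}, $M_j\le C$ for all $j$, and then $\sum E_j^2\le C\omega$ by
\eqref{sumE}. From \eqref{drift},
\[
  |a_n-a_0|\le C\sum_j\gamma_j^{1/2}E_j\le C\omega .
\]
If $r_0$ is small, then $|a_n|\ge1/2$ for all $n$, so $u$ does not tend to zero
at $O$. For $\eta\in C_0^\infty(B_{r_0})$ equal to $1$ near $O$, the function
$\eta u$ solves \eqref{dir} with some $f\in L^2(\Omega)$. Thus
$X_O\ne L^2(\Omega)$.

(b) If $f\in C_0^\infty(\Omega)$, then $u$ is a local solution near $O$, and
$M(r)\le M_*$ for small $r$. Use \eqref{exc} along a sequence of radii with
$\gamma(r)\to0$. It gives $\liminf_{r\to0}E(r)\le C_0sM_*$ for every
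$s\le1/4$. Lemma \ref{lem_cont} now applies.

(c) Write $E(y,r)$ and $M(y,r)$ for the quantities centered at $y$. Let $u$ be a
local solution in a ball $B_R$ in which $\Omega$ is monotone, and let $s>0$. We
claim that only finitely many $y\in B_{R/8}$ satisfy
\[
  \liminf_{r\to0}E(y,r)>s .
\]
By \eqref{Mbound}, $M(y,\rho)\le CM(R)$ for all $y\in B_{R/8}$ and
$\rho\le R/4$. Choose $\eps$ so that $\eps M(y,\rho)^2\le s^2/2$ for all these
$y$ and $\rho$, and let $\tau=\tau(\eps)$. Take $m$ distinct points with the
stated property. If $r$ is small, the balls of radius $r$ about them are
disjoint and lie in $B_{R/4}$, and $E(y,r)>s$ at each of the points. Add the
inequalities \eqref{tube} for these balls and apply Lemma \ref{lem_shift}. We
obtain
\[
  ms^2/2\le C\tau^{-1}M(R)^2,
\]
which proves the claim.

Cover $\partial\Omega$ by finitely many such balls $B_{R/8}$. By the claim and
Lemma \ref{lem_cont}, a given $f\in C_0^\infty(\Omega)$ belongs to $X_y$ for all
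but countably many of the points $y$ satisfying \eqref{wiener}. It remains to
apply this to a countable subset of $C_0^\infty(\Omega)$ that is dense in
$L^2(\Omega)$.
\end{proof}

\section{Proof of Theorem \ref{thm_ex}}\label{sec_ex}

The system will consist of three weakly coupled anisotropic Laplacians, and the
obstacles will lie near the three coordinate half-axes. Each obstacle converts
part of one component into another. The components measure distance differently,
so a disturbance that visits the three obstacles in turn comes back at a much
smaller scale with comparatively little loss of energy.

For $\lambda\in\mathbb C$ define an operator $\fA(\lambda)$ on $S^2$ by
\[
  L\bigl(r^\lambda v(\omega)\bigr)=r^{\lambda-2}\fA(\lambda)v,
  \qquad r=|x|,\quad\omega=x/r .
\]
Its transpose is $\fA(-1-\lambda)$. The symmetric operator $\fA_0=\fA(-1/2)$ is
coercive on $H^1(S^2)$, as one sees by applying the inequality in \eqref{cacc}
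to $r^{-1/2}\eta(\eps\log r)v(\omega)$ and letting $\eps\to0$. The difference
$\fA(\lambda)-\fA_0$ has order one and is polynomial in $\lambda$. For
$-1<\re\lambda<0$, convolution of $r^{\lambda-2}g(\omega)$ with $\Phi$ shows
that $\fA(\lambda)\cK_\lambda=I$, where $\cK_\lambda$ is the integral operator
on $S^2$ with kernel
\[
  \cK_\lambda(\omega,\tau)=\int_0^\infty\Phi(\omega-s\tau)\,s^\lambda\,ds .
\]
Call $\lambda$ an \emph{eigenvalue} of an open set $\Sigma\subset S^2$ if
$\fA(\lambda)v=0$ in $\Sigma$ for some nonzero $v\in\mathring H^1(\Sigma)$.

The first lemma allows us to replace thin pyramids by a potential. In its proof
the system is fixed, and constants may depend on all the data except $n$.

\begin{lemma}\label{lem_hom}
Let $m$ be a positive multiple of the indicator function of a finite union of
disjoint spherical caps, and let $V=m\Phi^{-1}$ on $S^2$. Suppose that
$\fA(\lambda_*)+V$ has a nontrivial kernel in $H^1(S^2)$. Then every
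neighborhood of $\lambda_*$ contains an eigenvalue of $S^2\setminus F$, for some
finite union $F$ of disjoint closed spherical squares.
\end{lemma}

\begin{proof}
Let $\cK=\cK_{-1/2}$ and $d=|\omega-\tau|$. Splitting the integral at
$|s-1|=2d$ gives
\begin{equation}\label{klog}
  \cK(\omega,\tau)=2\Phi(\tau)\log(1/d)+O(1),\qquad
  |D_\omega\cK(\omega,\tau)|\le C/d .
\end{equation}
Let $m_0=\int m$. For large $n$ choose points $\tau_1,\dots,\tau_n$, at mutual
distances at least $cn^{-1/2}$, such that $(m_0/n)\sum\delta_{\tau_i}$ converges
weakly to $m$. Put $\varrho=\exp(-n/(2m_0))$. Let $\nu_n$ spread the mass
$m_0/n$ uniformly over the cap of radius $\varrho$ about each $\tau_i$. Let
$F_n$ be the union of $n$ squares, each containing one of these caps and lying
in the concentric cap of radius $2\varrho$.

For a smooth vector function $\phi$ on $S^2$, define
\[
  \psi_n=\phi+\cK(V\phi)-\cK(\Phi^{-1}\phi\,\nu_n).
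\]
Consider the last potential within distance $3\varrho$ of $\tau_i$. By
\eqref{klog} and the choice of $\varrho$, the $i$-th cap contributes
$\phi(\tau_i)+o(1)$. The other caps contribute $\cK(V\phi)(\tau_i)+o(1)$. Indeed
they form a Riemann sum, and by the separation of the points, those within a
small distance $d$ of $\tau_i$ contribute $O(d^2\log(1/d))$. Thus, within
distance $3\varrho$ of $\tau_i$ and uniformly in $i$,
\[
  \psi_n=o(1),\qquad|D\psi_n|\le C+C(n\varrho)^{-1}\le C(n\varrho)^{-1}.
\]
In particular $\cK(\Phi^{-1}\phi\,\nu_n)$ is bounded on the support of $\nu_n$,
so its energy is bounded. Hence $\psi_n\to\phi$ weakly in $H^1$.

Let $\chi_i$ be the logarithmic cutoff about $\tau_i$ between the radii
$2\varrho$ and $\varrho^{1/2}$; its Dirichlet integral is $O(1/n)$. Let $\eta_i$
be the linear cutoff between the radii $2\varrho$ and $3\varrho$. Then
\[
  \tilde\psi_n=\psi_n-\sum_i\bigl[\psi_n(\tau_i)\chi_i
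  +(\psi_n-\psi_n(\tau_i))\eta_i\bigr]
\]
vanishes on $F_n$. The $n$ summands have disjoint supports and squared $H^1$
norms $o(1/n)+O(1/n^2)$. So $\tilde\psi_n-\psi_n\to0$ in $H^1$.

Let $R_n:H^{-1}(S^2)\to\mathring H^1(S^2\setminus F_n)$ solve the Dirichlet
problem for $\fA_0$, and let $R=(\fA_0+V)^{-1}$. The operators $R_n$ are
uniformly bounded. Suppose that $g_n\to g$ in $H^{-1}$ and that
$v_n=R_ng_n\to v$ weakly in $H^1$. Since $v_n=0$ on the support of $\nu_n$,
\[
  \langle g,\phi\rangle=\lim\langle g_n,\tilde\psi_n\rangle
  =\lim\langle v_n,\fA_0\psi_n\rangle=\langle v,(\fA_0+V)\phi\rangle .
\]
So $v=Rg$. The embeddings $H^{-1/2}\subset H^{-1}$ and $H^1\subset H^{1/2}$ are
compact, and therefore $R_n\to R$ in the norm of operators from $H^{-1/2}$ to
$H^{1/2}$. It follows that
\[
  J_n(\lambda)=I+R_n(\fA(\lambda)-\fA_0)\ \longrightarrow\
  J(\lambda)=I+R(\fA(\lambda)-\fA_0)
\]
in norm on $H^{1/2}$, locally uniformly in $\lambda$.

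These are holomorphic compact perturbations of the identity. As $J(-1/2)=I$, the
analytic Fredholm theorem shows that $J$ is invertible on every sufficiently
small circle about $\lambda_*$. Suppose that $J_n$ were invertible in the whole
enclosed disc for infinitely many $n$. The maximum principle would then bound
$J_n(\lambda_*)^{-1}$ uniformly for large such $n$. This is impossible, because
$J(\lambda_*)$ has a nontrivial kernel. So for large $n$ the operator
$J_n(\lambda)$ has a nontrivial kernel at some point of the disc, and this point
is an eigenvalue of $S^2\setminus F_n$.
\end{proof}

We now specify the system. For small $\theta,\delta>0$, with indices taken
modulo $3$, let
\begin{equation}\label{system}
  L(\xi)u\cdot u=\sum_{k=1}^3\xi_k^2
  \bigl(u_k^2+2\theta\delta\,u_ku_{k-1}+\delta^2u_{k-1}^2
  +\delta^4u_{k-2}^2\bigr).
\end{equation}
It has the form required in Theorem \ref{thm_ex}. If $P$ is the permutation
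matrix with $Pe_k=e_{k+1}$, then $\Phi(Px)=P\Phi(x)P^{-1}$.

Write $L=L_0+\theta L_1$. The symbol $L_0$ is diagonal, with entries
$\sum_kd_{ki}^2\xi_k^2$, where
\[
  (d_{1i},d_{2i},d_{3i})=(1,\delta,\delta^2),\quad(\delta^2,1,\delta),\quad
  (\delta,\delta^2,1)\qquad\text{for }i=1,2,3 .
\]
Its fundamental matrix $\Phi_0$ is diagonal, with entries
$\varphi_i(x)=\mathrm{const}\cdot(\sum_kx_k^2/d_{ki}^2)^{-1/2}$. We have
$-L_0\le L_1\le L_0$. Expanding $L^{-1}$ in \eqref{fund} therefore gives
\begin{equation}\label{expand}
  \Phi=\Phi_0^{1/2}\bigl(I+\theta\Psi+O(\theta^2)\bigr)\Phi_0^{1/2},
  \qquad|\Psi|\le1,
\end{equation}
uniformly in $x$ and $\delta$. Here $\Phi_0^{1/2}\Psi\Phi_0^{1/2}$ is the
integral \eqref{fund} with $L^{-1}$ replaced by $-L_0^{-1}L_1L_0^{-1}$.

The interaction between the half-axes is described by the matrices
\[
  T_k(\lambda)=\Phi_0(e_1)^{-1/2}\,\cK_\lambda(e_1,e_k)\,\Phi(e_k)^{-1}\,
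  \Phi_0(e_k)^{1/2},\qquad k=2,3 .
\]

\begin{lemma}\label{lem_T}
Fix $\lambda_0\in(-1/2,0)$ and put $\sigma=\lambda_0+1/2$. There are $\theta>0$,
a sequence $\delta\to0$, and a matrix $T$ such that, for
$\lambda=\lambda_0+\zeta/(2\log(1/\delta))$,
\[
  \delta^{2\sigma}T_2(\lambda)\to e^\zeta T,\qquad
  \delta^{2\sigma}T_3(\lambda)\to0
\]
locally uniformly in $\zeta\in\mathbb C$. Only the second row of $T$ is nonzero,
and $T_{23}<0$.
\end{lemma}

\begin{proof}
By \eqref{expand}, $T_k=H\,(I-\theta\Psi(e_k)+O(\theta^2))$, where the second
factor does not depend on $\lambda$, and
\[
  H_{ij}=\int_0^\infty
  \frac{I_{ij}+\theta\Psi_{ij}(e_1-se_k)+O(\theta^2)}
  {(1+s^2/\rho_i^2)^{1/4}(\rho_j^2+s^2)^{1/4}}\,s^\lambda\,ds,
  \qquad\rho_i=\frac{d_{ki}}{d_{1i}} .
\]
Use $(\rho_j^2+s^2)^{1/4}\ge s^{1/2}$ and substitute $s=\rho_it$. This shows
that, for $\lambda$ near $\lambda_0$, the $i$-th row of $T_k$ is
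$O(\rho_i^{\re\lambda+1/2})$. Now
\[
  (\rho_1,\rho_2,\rho_3)=(\delta,\delta^{-2},\delta)\ \text{ for }k=2,\qquad
  (\rho_1,\rho_2,\rho_3)=(\delta^2,\delta^{-1},\delta^{-1})\ \text{ for }k=3 .
\]
So the holomorphic matrices $\delta^{2\lambda+1}T_k(\lambda)$ are uniformly
bounded near $\lambda_0$, and all their rows tend to zero, except possibly the
second row for $k=2$. For fixed $\theta$, choose a sequence $\delta\to0$ along
which $\delta^{2\sigma}T_2(\lambda_0)$ has a limit $T$. The asserted convergence
follows from Cauchy's estimates, because
$\delta^{2\sigma}=e^\zeta\delta^{2\lambda+1}$.

It remains to compute $T_{23}$. The $(2,3)$ entry of $L_1(\xi)$ is
$d_{32}d_{33}\xi_3^2$. For $x=e_1-se_2$, the integrals in \eqref{fund} may be
taken over the line $\xi=(s,1,\xi_3)$, up to a common factor. On this line the
$i$-th entry of $L_0$ is $d_{3i}^2(\kappa_i^2+\xi_3^2)$, where, with
$s=\delta^{-2}t$,
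\[
  \kappa_2=\delta^{-1}\sqrt{1+t^2},\qquad
  \kappa_3=\delta^{-1}\sqrt{t^2+\delta^6}.
\]
From
\[
  \int_\dR\frac{d\xi_3}{\kappa^2+\xi_3^2}=\frac\pi\kappa,\qquad
  \int_\dR\frac{\xi_3^2\,d\xi_3}{(\kappa_2^2+\xi_3^2)(\kappa_3^2+\xi_3^2)}
  =\frac\pi{\kappa_2+\kappa_3}
\]
we get $\Psi_{23}(e_1-se_2)=-\sqrt{\kappa_2\kappa_3}/(\kappa_2+\kappa_3)$.
Letting $t\to\infty$ gives $\Psi_{23}(e_2)=-1/2$. Hence, for $k=2$ and
$\lambda=\lambda_0$,
\begin{align*}
  \delta^{2\sigma}H_{21}&=O(\theta),\qquad
  \delta^{2\sigma}H_{22}=\int_0^\infty\frac{t^{\lambda_0}\,dt}{\sqrt{1+t^2}}
  +O(\theta),\\
  \delta^{2\sigma}H_{23}&=-\theta\int_0^\infty
  \frac{t^{\lambda_0}\,dt}{\sqrt{1+t^2}+\sqrt{t^2+\delta^6}}+O(\theta^2),
\end{align*}
uniformly in $\delta$. Consequently
\[
  T_{23}=-\theta\int_0^\infty\Bigl(\frac1{\sqrt{1+t^2}+t}
  -\frac1{2\sqrt{1+t^2}}\Bigr)t^{\lambda_0}\,dt+O(\theta^2).
\]
The integrand is positive, so $T_{23}<0$ if $\theta$ is small.
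\end{proof}

\begin{lemma}\label{lem_eig}
In the setting of Lemma \ref{lem_T}, let $\Gamma_k$ be the closed cap of radius
$\delta^{100}$ about $e_k$. Let $m=\delta^{2\sigma}/|\Gamma_1|$ on
$\Gamma_1\cup\Gamma_2\cup\Gamma_3$ and $m=0$ elsewhere, and put $V=m\Phi^{-1}$.
For small $\delta$ in the sequence there are $\lambda_*(\delta)\to\lambda_0$ such
that $\fA(\lambda_*)+V$ has a nontrivial kernel.
\end{lemma}

\begin{proof}
It suffices to find a nonzero continuous solution of $v+\cK_\lambda(Vv)=0$ on
the three caps, since this equation then extends $v$ to an element of the
kernel. We require $v(P\omega)=Pv(\omega)$ and write $v=\Phi_0(e_1)^{1/2}g$ on
$\Gamma_1$. By symmetry only the equation on $\Gamma_1$ is needed. It reads
\begin{equation}\label{eqg}
  g(\omega)+\frac{\delta^{2\sigma}}{|\Gamma_1|}\sum_{k=1}^3\int_{\Gamma_1}
  T_k(\lambda;\omega,P^{k-1}\tau)\,P^{k-1}g(\tau)\,d\tau=0,
\end{equation}
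where
\[
  T_k(\lambda;\omega,\tau)=\Phi_0(e_1)^{-1/2}\,\cK_\lambda(\omega,\tau)\,
  \Phi(\tau)^{-1}\,\Phi_0(e_k)^{1/2}.
\]
By \eqref{fund}, on $S^2$ we have $cI\le\Phi,\Phi_0\le C\delta^{-4}I$ and
$|D\Phi|\le C\delta^{-8}$. So for $k=2,3$ the kernels in \eqref{eqg} equal
$T_k(\lambda)+O(\delta)$, uniformly for $\lambda$ near $\lambda_0$.

Consider $k=1$. The same bounds and \eqref{expand} show that
$\Phi_0(e_1)^{1/2}\Phi(\tau)^{-1}\Phi_0(e_1)^{1/2}$ is uniformly bounded on
$\Gamma_1$. Hence, by \eqref{expand} again,
\[
  |T_1(\lambda;\omega,\tau)|\le C\sum_i\int_0^\infty
  \frac{s^{\re\lambda}\,ds}{|\omega-s\tau|_i},
  \qquad|x|_i:=\frac{\varphi_i(e_1)}{\varphi_i(x)} .
\]
Each $|\cdot|_i$ is a Euclidean norm with $|e_1|_i=1$ and
$\delta^2|x|\le|x|_i\le\delta^{-2}|x|$. Therefore
\[
  |\omega-s\tau|_i^2=|\tau|_i^2(s-s_0)^2+d^2,
\]
where $|\tau|_i$ and $s_0$ are close to $1$ and $d\ge c\delta^2|\omega-\tau|$.
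It follows that $|T_1|\le C\log(1/(\delta|\omega-\tau|))$. Thus the term $k=1$
in \eqref{eqg} has norm $O(\delta^{2\sigma}\log(1/\delta))$ on $C(\Gamma_1)$.

Let $\bar g$ be the mean of $g$ over $\Gamma_1$. By Lemma \ref{lem_T},
$TP\bar g=\ell(g)e_2$, where $\ell$ is a linear functional, bounded uniformly in
$\delta$, with $\ell(e_2)=T_{23}$. In terms of the variable $\zeta$ of that
lemma, \eqref{eqg} becomes
\[
  (I+\mathcal E(\zeta))g+e^\zeta\ell(g)e_2=0 .
\]
Here $\mathcal E$ is holomorphic and tends to zero in norm, locally uniformly.
The function $g=(I+\mathcal E(\zeta))^{-1}e_2$ is a solution provided that
\[
  1+e^\zeta\ell\bigl((I+\mathcal E(\zeta))^{-1}e_2\bigr)=0 .
\]
The left side converges to $1+e^\zeta T_{23}$. By Hurwitz's theorem it has a
zero near $-\log|T_{23}|$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ex}]
Take $\lambda_0\in(-1/2,-\beta)$. Lemmas \ref{lem_eig} and \ref{lem_hom} provide
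a system \eqref{system} and a union $F$ of disjoint squares such that
$S^2\setminus F$ has an eigenvalue $\lambda$ with $-1/2<\re\lambda<-\beta$. Let
$\Omega$ be the cube with the closed cone over $F$ removed.

The Dirichlet problem for $\fA(\lambda)$ has index zero, so $-1-\lambda$ is an
eigenvalue too. Let $v$ be a corresponding eigenfunction and
$u^*=r^{-1-\lambda}v$. Take $\eta\in C_0^\infty(B_1)$ equal to $1$ near $O$. In
$\Omega$, the function $L(\eta u^*)$ belongs to $L^2$. Let
$z\in\mathring H^1(\Omega)$ solve $Lz=L(\eta u^*)$, and put $Z=\eta u^*-z$. Then
$LZ=0$ in $\Omega$. Moreover $Z\ne0$, because $u^*$ has infinite energy near
$O$. Choose a real $f\in C_0^\infty(\Omega)$ with $\int f\cdot Z\,dx\ne0$, and
let $u$ solve \eqref{dir}.

Put $\zeta_r=1-\chi_r$, with $\chi_r$ as in Section \ref{sec_bd}. For small $r$,
\[
  \int f\cdot Z\,dx=\sB(u,\zeta_rZ)-\sB(Z,\zeta_ru)
  =\int D_i\zeta_r\bigl(A^{ij}D_ju\cdot Z-A^{ij}D_jZ\cdot u\bigr)\,dx .
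\]
Since $u^*$ is homogeneous, $z\in H^1$ and $\re\lambda>-1/2$, we have
\[
  \int_{B_r\setminus B_{r/8}}\bigl(r^{-1}|DZ|^2+r^{-3}|Z|^2\bigr)\,dx
  \le Cr^{-2-2\re\lambda}.
\]
The Cauchy--Schwarz inequality now gives
$|\int f\cdot Z\,dx|\le Cr^{-\re\lambda}M(r)$. Thus
$M(r)\ge cr^{\re\lambda}\ge cr^{-\beta}$, and the theorem follows from the first
inequality in \eqref{basic}.
\end{proof}

\end{document}
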